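\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{problem}{Problem}
\newtheorem{aproposition}{Proposition}
\renewcommand{\theaproposition}{\Alph{aproposition}}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cnf}{\mathrm{cnf}}

\title{The depth-three complexity of projective planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Sigma_3(G)$ be the least $s$ such that the bipartite graph $G$ is a union of $s$ disjointness graphs of set systems on $s$ elements. An explicit $n$ by $n$ graph with $\Sigma_3(G)\ge n^{\Omega(1)}$ would give strongly exponential lower bounds for depth-three circuits. Following Pudl\'ak, R\"odl and Savick\'y, and Jukna, the densest $C_4$-free graphs have been candidates for such a bound, above all the incidence graph $P_q$ of the projective plane over $\F_q$. We prove that in fact
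\[ \Sigma_3(P_q)=n^{o(1)}, \]
and we prove a bound $q^{o(1)}$ for every graph defined by a bounded system of polynomial equations over $\F_q$.

We also show that for every $\varepsilon>0$, a single disjointness graph on $O_\varepsilon(\log n)$ elements can be $C_4$-free and have average degree $n^{1/2-\varepsilon}$. Katz had achieved average degree about $n^{1/10}$, and the exponent $1/2$ is best possible. The same method gives $n$ points and $n$ hyperplanes in $\R^d$ whose incidence graph is $C_4$-free and has $\Omega(n^{3/2-1/(4d-2)})$ edges.
\end{abstract}

\section{Introduction}

Let $G$ be a bipartite graph with parts $U$ and $V$. A {\em rectangle} is a set $A\times B$ with $A\subseteq U$ and $B\subseteq V$. Write $\cnf(G)$ for the least number of rectangles whose union is exactly the set of nonadjacent pairs in $U\times V$. Equivalently, $\cnf(G)\le w$ if the vertices can be labelled with subsets of a $w$-element set so that $x\in U$ and $y\in V$ are adjacent exactly when their labels are disjoint. The {\em depth-three complexity} $\Sigma_3(G)$ is the least $s$ such that $G$ is a union of at most $s$ graphs $H$ with parts $U,V$ and $\cnf(H)\le s$.

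These parameters come from the theory of graph complexity of Pudl\'ak, R\"odl and Savick\'y~\cite{PRS}. When $U=V=\{0,1\}^m$, a disjunction of literals is false on a rectangle, so every OR-AND-OR circuit deciding adjacency in $G$ has at least $\Sigma_3(G)$ gates. An explicit $n$ by $n$ graph with $\Sigma_3(G)\ge n^{\Omega(1)}$ would therefore give a $2^{\Omega(m)}$ lower bound for such circuits. By a theorem of Valiant~\cite{V}, it would also give a superlinear lower bound for circuits of logarithmic depth.

The suggestion that dense $C_4$-free graphs have high complexity goes back to~\cite{PRS}. Jukna~\cite{J06,Jbook} proposed that $\cnf(G)\ge D^{\Omega(1)}$ for every $C_4$-free graph $G$ of average degree $D$, which would give $\Sigma_3(G)\ge D^{\Omega(1)}$ as well. Katz~\cite{Katz} found random counterexamples with $\cnf(G)=O(\log n)$ and $D$ about $n^{1/10}$. This did not close the approach, since a $C_4$-free graph can have $D$ of order $n^{1/2}$, and the application only needs the bound for $D\ge n^{1/2-\varepsilon}$. The principal remaining candidate, discussed in Jukna's survey~\cite{Jsurvey}, is the incidence graph $P_q$ of the projective plane over $\F_q$, whose parts have size $n=q^2+q+1$.

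Two standard facts point towards a polynomial lower bound for this graph. The eigenvalue bound (\ref{mixing}) below gives $\cnf(P_q)=\Omega(n^{1/2})$. Also, at most $2^{2ns^2}$ graphs with given parts have $\Sigma_3\le s$, so almost all subgraphs of $P_q$ have depth-three complexity $\Omega(n^{1/4})$. Our first result shows that $P_q$ itself has no such lower bound.

\begin{theorem}\label{plane}
Let $n=q^2+q+1$. If $q$ is a prime, or a power of a fixed prime, then
\[ \Sigma_3(P_q)\le \exp\bigl(O(\sqrt{\log n\log\log n})\bigr). \]
For every prime power $q$,
\[ \Sigma_3(P_q)\le \exp\bigl(O((\log n)^{2/3}(\log\log n)^{1/3})\bigr)=n^{o(1)}. \]
\end{theorem}

We do not know the true order of $\Sigma_3(P_q)$, or even the answer to the following question.

\begin{problem}
Is $\Sigma_3(P_q)$ bounded by a power of $\log n$?
\end{problem}

The only property of $P_q$ that we use is that adjacency is given by a polynomial equation. We show in Section~\ref{secplane} that $\Sigma_3(G)\le q^{o(1)}$ whenever $G$ is defined over $\F_q$ by a bounded number of equations of bounded degree in a bounded number of variables. So other algebraic extremal graphs, such as the norm graphs~\cite{KRS}, cannot take the place of $P_q$. The method also reaches the bipartite Paley graph, in which $x,y\in\F_q$ are adjacent if $x-y$ is a nonzero square. Its depth-three complexity is at most $q^{1/L+o(1)}$ when $L$ is fixed and $q$ is the $L$th power of an odd prime power. This says nothing for prime $q$.

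\begin{problem}
Do the bipartite Paley graphs of prime order $q$ have depth-three complexity $q^{o(1)}$?
\end{problem}

By the pigeonhole principle, Theorem~\ref{plane} gives a $C_4$-free graph $G$ with $n^{3/2-o(1)}$ edges and $\cnf(G)=n^{o(1)}$. Our second result brings the number of rectangles down to that in Katz's examples, at every density exponent below the extremal one.

\begin{theorem}\label{logclauses}
For every $\varepsilon>0$ there exists $C>0$ such that, for all sufficiently large $n$, some $C_4$-free $n$ by $n$ bipartite graph $G$ satisfies
\[ |E(G)|\ge n^{\frac32-\varepsilon}\qquad\mbox{and}\qquad \cnf(G)\le C\log n. \]
\end{theorem}

Neither the exponent $3/2$ nor the order $\log n$ can be improved. Indeed, a $C_4$-free graph has $O(n^{3/2})$ edges~\cite{KST}. Moreover, its vertices of degree at least two in $U$ need distinct labels, so $2^{\cnf(G)}\ge |E(G)|/n-1$.

For prime $q$, the pieces into which we divide $P_q$ are defined by incidence between points and hyperplanes in a real space. This leads to a geometric version of Theorem~\ref{logclauses}.

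\begin{theorem}\label{real}
For each fixed $d\ge2$, there exist $n$ points and $n$ hyperplanes in $\R^d$ whose incidence graph is $C_4$-free and has
\[ \Omega\bigl(n^{\frac32-\frac1{4d-2}}\bigr) \]
edges.
\end{theorem}

For $d=2$ this is the grid example of Elekes~\cite{E}, with exponent $4/3$. For $d=3$ it recovers the exponent $7/5$ of Brass and Knauer~\cite{BK}. In higher dimensions, the constructions of~\cite{BK}, of Balko, Cibulka and Valtr~\cite{BCV}, and of Sudakov and Tomon~\cite{ST} also pass between prime fields and the integer lattice, but they exclude $K_{t,t}$ for a large constant $t$ rather than $C_4$. Theorem~\ref{real} shows that semi-algebraic $C_4$-free graphs of bounded complexity can have $n^{3/2-\varepsilon}$ edges. In the appendix we prove that a loss of order $1/d$ in the exponent is necessary for subgraphs of a projective plane with $n$ points. We do not know whether it is necessary in general.

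Several ideas in the proofs are borrowed. Expanding numbers into digits and then fixing a quantity of small range is the idea of Behrend's construction~\cite{B}. Writing one factor of a modular product in digits, and moving the powers of the base to the other factor, is a standard device in lattice cryptography~\cite{BGV}. Integer inner products were tested with small moduli by Chattopadhyay, Lovett and Vinyals~\cite{CLV}, and our square-root tradeoff resembles the Merlin--Arthur protocol of Aaronson and Wigderson~\cite{AW}. The use of curves to multiply in a large finite field is due to Chudnovsky and Chudnovsky~\cite{CC}, and Rubinstein~\cite{Ru} used curves to keep the alphabet bounded in a protocol of this kind.

\section{Proof of Theorem \ref{plane}}\label{secplane}

Let $R$ be a commutative ring. Call $G$ an {\em equation graph of dimension $r$ over $R$} if there are maps $u:U\to R^r$ and $v:V\to R^r$ and an element $c\in R$ such that
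\[ xy\in E(G)\quad\Longleftrightarrow\quad \sum_{i=1}^r u_i(x)v_i(y)=c. \]
The maps need not be injective. Fixing homogeneous coordinates for each point and each line shows that $P_q$ is an equation graph of dimension three over $\F_q$. Theorem~\ref{plane} is therefore a special case of the next result.

\begin{theorem}\label{general}
Fix $r\ge1$, and let $G$ be an equation graph of dimension $r$ over $\F_q$, where $q$ is a sufficiently large power of a prime $p$. Then
\[ \log\Sigma_3(G)=O_r\bigl((\log q)^{2/3}(\log\log q)^{1/3}\bigr). \]
If $q=p$ or $p\le\log q$, then $\log\Sigma_3(G)=O_r(\sqrt{\log q\log\log q})$.
\end{theorem}

An {\em $(a,b)$-cover} of $G$ is a representation of $G$ as a union of at most $a$ graphs $H$ with $\cnf(H)\le b$. Clearly $\cnf(H\cap H')\le\cnf(H)+\cnf(H')$. By the distributive law, if $G_1,\dots,G_t$ have the same parts and each has an $(a,b)$-cover, then
\begin{equation}\label{intersect}
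G_1\cap\dots\cap G_t\ \mbox{ has an $(a^t,tb)$-cover.}
\end{equation}

We need three lemmas. The first deals with small rings.

\begin{lemma}\label{small}
If $G$ is an equation graph of dimension $r$ over a finite ring $R$, then $\cnf(G)\le|R|^r$.
\end{lemma}

\begin{proof}
The set of nonadjacent pairs is the union over $\xi\in R^r$ of the rectangles
$\{x:u(x)=\xi\}\times\{y:\xi\cdot v(y)\ne c\}$.
\end{proof}

The second lemma contains the main step. A congruence $uv\equiv c\pmod p$ with $0\le u,v<p$ is equivalent to one of the integer equations $uv=c+\kappa p$, but there are about $p$ possible quotients $\kappa$. We replace the product by a congruent sum which is only slightly larger than $p$, so that few quotients remain.

\begin{lemma}\label{prime}
Let $p$ be a prime, let $L\ge1$ be an integer, and let $G$ be an equation graph of dimension $r$ over $\F_p$. Then $G$ is a union of at most $2rLp^{1/L}$ equation graphs $H$ of dimension $rL$ over $\Z$, each satisfying
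\[ \cnf(H)\le T^{rL+1},\qquad\mbox{where }\ T=7+\lceil\log_2(rLp^2)\rceil. \]
\end{lemma}

\begin{proof}
Identify $\F_p$ with $\{0,1,\dots,p-1\}$, and put $X=\lceil p^{1/L}\rceil$. Then $X^L\ge p$ and $2\le X\le\min\{p,2p^{1/L}\}$. For $x\in U$, expand each coordinate in base $X$:
\[ u_i(x)=\sum_{j=0}^{L-1}u_{ij}(x)X^j,\qquad 0\le u_{ij}(x)<X. \]
For $y\in V$, let $v_{ij}(y)\in\{0,1,\dots,p-1\}$ be the residue of $X^jv_i(y)$ modulo $p$. Consider the integer
\[ S(x,y)=\sum_{i=1}^r\sum_{j=0}^{L-1}u_{ij}(x)v_{ij}(y). \]
It satisfies
\[ S(x,y)\equiv u(x)\cdot v(y)\pmod p\qquad\mbox{and}\qquad 0\le S(x,y)<rLXp. \]
For each integer $\kappa$ with $0\le\kappa<rLX$, let $H_\kappa$ consist of the pairs with $S(x,y)=c+\kappa p$. These are equation graphs of dimension $rL$ over $\Z$, and their union is $G$.

Fix $\kappa$. For every pair $(x,y)$ we have
\[ |S(x,y)-c-\kappa p|<rLXp\le rLp^2<2^T. \]
Since $T\ge7$, the least common multiple of $2,3,\dots,T$ is at least $2^T$ (see~\cite{N}). So $xy\in E(H_\kappa)$ if and only if $S(x,y)\equiv c+\kappa p\pmod m$ for all $2\le m\le T$. Each of these congruences defines an equation graph of dimension $rL$ over $\Z/m\Z$. Lemma~\ref{small} now gives
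\[ \cnf(H_\kappa)\le\sum_{m=2}^T m^{rL}\le T^{rL+1}. \qedhere \]
\end{proof}

The third lemma is the analogue for polynomials.

\begin{lemma}\label{extension}
Let $q=p^k$, let $L\ge1$ be an integer, and let $K$ be the smallest field of characteristic $p$ with at least $2k$ elements. Every equation graph of dimension $r$ over $\F_q$ is a union of at most $q^{1/L}$ graphs, each of which is an intersection of $2k$ equation graphs of dimension $rL$ over $K$.
\end{lemma}

\begin{proof}
Write $\F_q=\F_p[t]/(f)$ with $\deg f=k$, and identify $\F_q$ with the polynomials of degree less than $k$. Put $h=\lceil k/L\rceil$, and write
\[ u_i(x)=\sum_{j=0}^{L-1}u_{ij}(x)t^{hj},\qquad \deg u_{ij}(x)<h. \]
Let $v_{ij}(y)$ be the remainder of $t^{hj}v_i(y)$ on division by $f$. The polynomial $S(x,y)=\sum_{i,j}u_{ij}(x)v_{ij}(y)$ has degree at most $k+h-2$, and it is congruent to $u(x)\cdot v(y)$ modulo $f$. Thus $xy$ is an edge if and only if $S(x,y)=c+\kappa f$ for some polynomial $\kappa$ of degree at most $h-2$. Counting the zero polynomial, there are $p^{h-1}\le q^{1/L}$ choices for $\kappa$.

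Fix $\kappa$, and fix $2k$ distinct elements of $K$. The polynomial $S(x,y)-c-\kappa f$ has degree less than $2k$, so it is zero if and only if it vanishes at all of these elements. Vanishing at one of them defines an equation graph of dimension $rL$ over $K$.
\end{proof}

{\bf Proof of Theorem~\ref{general}.}
Write $q=p^k$. Note that $k\le\log_2q$, and that the field in Lemma~\ref{extension} has $|K|\le2kp$. By Lemmas~\ref{small} and~\ref{extension}, for every $L\ge1$ the graph $G$ has an $(a,b)$-cover with
\begin{equation}\label{smallchar}
a=q^{1/L}\qquad\mbox{and}\qquad b=2k(2kp)^{rL}.
\end{equation}
Use (\ref{smallchar}) if $p\le\log q$, and use Lemma~\ref{prime} if $q=p$. In both cases, for $L\le\log q$,
\[ \log\Sigma_3(G)=O_r\Bigl(\frac{\log q}{L}+L\log\log q\Bigr). \]
Taking $L=\lceil(\log q/\log\log q)^{1/2}\rceil$ proves the second assertion.

For the first assertion, take $L=\lceil(\log q/\log\log q)^{1/3}\rceil$. It is enough to show that
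\begin{equation}\label{target}
\log\Sigma_3(G)=O_r\Bigl(\frac{\log q}{L}+L^2\log\log q\Bigr).
\end{equation}
If $p\le L^L$, this follows from (\ref{smallchar}). Suppose that $p>L^L$. As $q$ is large, we have $L\ge2r$ and $p>2\log_2q\ge2k$, so $K=\F_p$. Apply Lemma~\ref{prime} to each equation graph of dimension $rL$ supplied by Lemma~\ref{extension}. Since $2r\le L<p^{1/L}$, each of them has an $(a,b)$-cover with
\[ a=2rL^2p^{1/L}\le p^{4/L}\qquad\mbox{and}\qquad \log b=O_r(L^2\log\log q). \]
By (\ref{intersect}), an intersection of $2k$ of them has a $(q^{8/L},2kb)$-cover. Hence $G$ has a $(q^{9/L},2kb)$-cover, and (\ref{target}) follows. \qed

\bigskip

We finish this section with the two consequences stated in the introduction. Fix $t$, and suppose that $U,V\subseteq\F_q^t$ and that the edges of $G$ are the common zeros in $U\times V$ of $t$ polynomials of degree at most $t$. Each polynomial can be written as $\sum_\alpha x^\alpha g_\alpha(y)$ with at most $\binom{2t}{t}$ terms. So $G$ is an intersection of $t$ equation graphs of bounded dimension, and $\Sigma_3(G)\le q^{o(1)}$ by Theorem~\ref{general} and (\ref{intersect}).

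Next let $q=Q^L$, where $Q$ is an odd prime power and $L$ is fixed, and let $N:\F_q\to\F_Q$ be the norm. Since $z^{(q-1)/2}=N(z)^{(Q-1)/2}$, adjacency in the bipartite Paley graph depends only on
\[ N(x-y)=\prod_{j=0}^{L-1}\bigl(x^{Q^j}-y^{Q^j}\bigr). \]
Each value of this norm defines an equation graph of dimension $2^L$ over $\F_q$. The Paley graph is a union of fewer than $Q$ of these, so its depth-three complexity is at most $q^{1/L+o(1)}$.

\section{Proof of Theorem \ref{logclauses}: Logarithmically many rectangles}

For fixed $p$ and $L$, the bound (\ref{smallchar}) uses $(\log q)^{O(L)}$ rectangles, because the field $K$ must grow to contain $2k$ evaluation points. We keep this field fixed by replacing polynomials with functions on a curve that has many rational points.

All curves below are smooth, projective and absolutely irreducible. We use the following facts about a curve of genus $g$ over $\F_Q$, which can be found in~\cite[Chapters 1 and 5]{St}. The Riemann--Roch space $\cL(D)$ of a divisor $D$ is zero if $\deg D<0$. If $\deg D\ge0$, then
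\begin{equation}\label{RR}
\deg D+1-g\le\dim\cL(D)\le\deg D+1,
\end{equation}
with equality on the left when $\deg D\ge2g-1$. The curve has a place of degree $k$ for every $k\ge4g+3$.

The curves we need are the reductions of the modular curves $X_0(\ell)$. The following estimates for them are classical; see Ogg~\cite{O} and Tsfasman, Vl\u{a}du\c{t} and Zink~\cite{TVZ}.

\begin{lemma}\label{curve}
For distinct primes $p$ and $\ell$, there is a curve over $\F_{p^2}$ of genus at most $(\ell+1)/12$ with at least $(p-1)(\ell+1)/12$ rational points.
\end{lemma}

The next lemma takes the place of the expansion into digits.

\begin{lemma}\label{digits}
Let $q=Q^k$, and let $W$ be an $\F_Q$-subspace of $\F_q$ of dimension at least $k/L$. Then there exist $\theta_1,\dots,\theta_L\in\F_q$ such that $\theta_1W+\dots+\theta_LW=\F_q$.
\end{lemma}

\begin{proof}
It suffices to show that for any subspaces $A,B$ there exists $\theta\ne0$ with
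\[ \dim(A+\theta B)=\min\{k,\dim A+\dim B\}. \]
Suppose first that $|A||B|\le q$. The number of ratios of a nonzero element of $A$ to a nonzero element of $B$ is at most $(|A|-1)(|B|-1)<q-1$. Any nonzero $\theta$ which is not such a ratio has $A\cap\theta B=\{0\}$.

If $|A||B|>q$, take orthogonal complements with respect to the trace form. Then $|A^\perp||B^\perp|<q$, so the first case gives $\theta\ne0$ with $A^\perp\cap\theta^{-1}B^\perp=\{0\}$. This intersection equals $(A+\theta B)^\perp$, so $A+\theta B=\F_q$.
\end{proof}

{\bf Proof of Theorem~\ref{logclauses}.}
Fix an integer $L\ge\max\{5,3/\varepsilon\}$ and a prime $p>6L$, and put $Q=p^2$. Given a large $n$, let $k$ be the largest integer with $Q^{2k}\le n$, and put $q=Q^k$. Thus $q>\sqrt n/Q$. Let $\Gamma$ be the bipartite graph on two copies of $\F_q^2$ in which $(x,y)$ is adjacent to $(a,b)$ if $y=ax+b$. It is $C_4$-free and has $q^3$ edges. We will find the required graph inside $\Gamma$.

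By Bertrand's postulate, there is a prime $\ell$ with $6k/L\le\ell+1\le12k/L$, and $\ell\ne p$ since $k$ is large. Lemma~\ref{curve} gives a curve over $\F_Q$ of genus $g\le k/L$ with at least $3k$ rational points. Choose distinct rational points $O,R_1,\dots,R_{2k}$. Since $k\ge4g+3$, we may also choose a place $P$ of degree $k$. Identify its residue field with $\F_q$, and let $\pi$ denote evaluation at $P$. This is a homomorphism of $\F_Q$-algebras from $\bigcup_{j\ge0}\cL(jO)$ to $\F_q$, and its kernel in $\cL(jO)$ is $\cL(jO-P)$.

Put $h=\lceil k/L\rceil$, and let
\[ Y=\cL((h+g)O)\qquad\mbox{and}\qquad Z=\cL((k+2g)O). \]
As $h+g<k$, the map $\pi$ is injective on $Y$, so $\dim\pi(Y)\ge h+1$ by (\ref{RR}). Also by (\ref{RR}),
\[ \dim\pi(Z)=(k+g+1)-(g+1)=k, \]
so $\pi(Z)=\F_q$. Let $\theta_1,\dots,\theta_L$ be given by Lemma~\ref{digits} for $W=\pi(Y)$.

For each vertex $(x,y)$ in the first part of $\Gamma$, fix functions $x_1,\dots,x_L\in Y$ and $\tilde y\in Z$ with
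\[ x=\sum_{j=1}^L\theta_j\pi(x_j)\qquad\mbox{and}\qquad y=\pi(\tilde y). \]
For each vertex $(a,b)$ in the second part, fix $a_1,\dots,a_L,\tilde b\in Z$ with $\pi(a_j)=\theta_ja$ and $\pi(\tilde b)=b$. To a pair of vertices, one from each part, associate the function
\[ S=\sum_{j=1}^Lx_ja_j+\tilde b-\tilde y\ \in\ \cL(mO),\qquad\mbox{where }\ m=k+3g+h. \]
Then $\pi(S)=ax+b-y$, so the pair is an edge of $\Gamma$ if and only if $S\in\cL(mO-P)$.

For $\kappa\in\cL(mO-P)$, let $G_\kappa$ consist of all pairs with $S=\kappa$. These graphs partition the edges of $\Gamma$. Since $m-k\le4k/L+1$, there are at most $Q^2q^{4/L}$ of them, by (\ref{RR}). We may therefore fix $\kappa$ such that
\[ |E(G_\kappa)|\ge Q^{-2}q^{3-4/L}\ge Q^{-5}n^{\frac32-\frac2L}\ge n^{\frac32-\varepsilon}. \]
The graph $G_\kappa$ is $C_4$-free because it is contained in $\Gamma$.

It remains to bound $\cnf(G_\kappa)$. A nonzero function in $\cL(mO)$ has at most $m$ zeros, and $m<2k$. Consequently $S=\kappa$ if and only if
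\[ \sum_{j=1}^Lx_j(R_i)a_j(R_i)+\tilde b(R_i)-\tilde y(R_i)=\kappa(R_i)\qquad\mbox{for all }1\le i\le2k. \]
Each of these conditions defines an equation graph of dimension $L+2$ over $\F_Q$. Lemma~\ref{small} gives $\cnf(G_\kappa)\le2kQ^{L+2}$.

Finally, add isolated vertices to $G_\kappa$ until both parts have size $n$. This needs at most two more rectangles. Since $2k\le\log_2 n$, and $Q$ and $L$ depend only on $\varepsilon$, the resulting graph $G$ has $\cnf(G)=O_\varepsilon(\log n)$. \qed

\section{Proof of Theorem \ref{real}}

We use the digits from Lemma~\ref{prime}. Instead of fixing the quotient $\kappa$, we absorb it into the last coordinate.

\medskip

{\bf Proof of Theorem~\ref{real}.}
Put $L=d-1$, let $p$ be a prime, and put $X=\lceil p^{1/L}\rceil$ and $B=LXp$. For $x\in\{0,1,\dots,p-1\}$, let $x_0,\dots,x_{L-1}$ be the digits of $x$ in base $X$. For $a\in\{0,1,\dots,p-1\}$, let $a_j\in\{0,1,\dots,p-1\}$ be the residue of $X^ja$ modulo $p$. Take the points
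\[ (x_0,\dots,x_{L-1},y)\in\R^d\qquad\mbox{with }\ 0\le x<p,\quad 0\le y<2B, \]
and the hyperplanes
\[ \Bigl\{(z_0,\dots,z_L):z_L=\sum_{j=0}^{L-1}a_jz_j+b\Bigr\}\qquad\mbox{with }\ 0\le a<p,\quad 0\le b<B, \]
where $x,y,a,b$ are integers. The hyperplanes are distinct because $a_0=a$. Since $0\le\sum_ja_jx_j<B$, each hyperplane contains exactly one of the points for each value of $x$. So we have $2pB$ points, $pB$ hyperplanes and $p^2B$ incidences.

Suppose that two distinct points, with parameters $(x,y)$ and $(x',y')$, lie on the hyperplane with parameters $(a,b)$. Then $x\ne x'$. As $\sum_ja_jx_j\equiv ax\pmod p$, we have
\[ y-y'\equiv a(x-x')\pmod p. \]
Thus the two points determine $a$, and then they determine $b$. This shows that the incidence graph is $C_4$-free.

Given a large $n$, choose $p$ by Bertrand's postulate so that $2pB\le n$ and $p=\Omega(n^{L/(2L+1)})$. Add points and hyperplanes creating no new incidences until there are $n$ of each. The number of incidences is
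\[ p^2B=\Omega(p^{3+1/L})=\Omega\bigl(n^{\frac{3L+1}{2L+1}}\bigr)=\Omega\bigl(n^{\frac32-\frac1{4d-2}}\bigr), \]
as required. \qed

\section{Appendix}

For prime $q$ and fixed $d$ divisible by three, Lemma~\ref{prime} writes $P_q$ as a union of $O(q^{3/d})$ equation graphs of dimension $d$ over $\R$. Here we show that $\Omega(q^{1/(d+1)})$ such graphs are necessary, so the exponent in that lemma has the right order.

The incidence matrix $M$ of a projective plane of order $q$ satisfies $MM^{\mathsf T}=qI+J$, where $J$ is the all-ones matrix. By the expander mixing lemma (see Alon~\cite{A}), the number $e(A,B)$ of incidences between a set $A$ of points and a set $B$ of lines therefore satisfies
\begin{equation}\label{mixing}
\Bigl|e(A,B)-\frac{q+1}{q^2+q+1}|A||B|\Bigr|\le\sqrt{q|A||B|}.
\end{equation}

We also use Matou\v{s}ek's partition theorem~\cite{M}. A hyperplane {\em crosses} a set if it meets the set without containing it. The theorem states that for $2\le s<m$, any $m$ points in $\R^d$ can be partitioned into classes $A_i$ with $s\le|A_i|<2s$, each contained in a relatively open simplex $\Delta_i$, so that every hyperplane crosses $O_d((m/s)^{1-1/d})$ of the simplices.

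\begin{aproposition}\label{limit}
Fix $d\ge2$. Let $G$ be a subgraph of the incidence graph of a projective plane of order $q$. If $G$ is an equation graph of dimension $d$ over $\R$, then
\[ |E(G)|=O\bigl(q^{3-\frac1{d+1}}\bigr). \]
\end{aproposition}

\begin{proof}
Discard the vertices of degree at most one in $G$, losing $O(q^2)$ edges. As $G$ is $C_4$-free, the maps $u$ and $v$ are injective on the remaining vertices. Discard also the vertex $y$ with $v(y)=0$, if there is one. We now regard the vertices $x$ as $m=O(q^2)$ distinct points $u(x)\in\R^d$, and each vertex $y$ as the hyperplane $\{z:z\cdot v(y)=c\}$.

Put $s=\lceil q^{(d+2)/(d+1)}\rceil$. If $m\le s$, then at most $s(q+1)$ edges remain, which is within the required bound. Otherwise, apply the partition theorem. At most one of our hyperplanes contains a given $\Delta_i$, since $|A_i|\ge2$ and $G$ is $C_4$-free. Such containments account for at most $m$ edges.

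Every other edge joins some $A_i$ to the set $B_i$ of hyperplanes crossing $\Delta_i$, and
\[ \sum_i|B_i|=O\bigl(q^2(m/s)^{1-1/d}\bigr)=O\bigl(q^{2+\frac{d-1}{d+1}}\bigr). \]
View $A_i$ and $B_i$ as sets of points and lines of the projective plane. By (\ref{mixing}) and the Cauchy--Schwarz inequality, the number of these edges is at most
\[ \sum_i\Bigl(\frac{|A_i||B_i|}{q}+\sqrt{q|A_i||B_i|}\Bigr)
\le\frac{2s}{q}\sum_i|B_i|+\Bigl(qm\sum_i|B_i|\Bigr)^{1/2}. \]
Both terms on the right are $O(q^{3-1/(d+1)})$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AW} S. Aaronson and A. Wigderson, Algebrization: a new barrier in complexity theory, {\em ACM Trans. Comput. Theory} 1 (2009), Article 2.

\bibitem{A} N. Alon, Eigenvalues, geometric expanders, sorting in rounds, and Ramsey theory, {\em Combinatorica} 6 (1986), 207--219.

\bibitem{BCV} M. Balko, J. Cibulka and P. Valtr, Covering lattice points by subspaces and counting point-hyperplane incidences, {\em Discrete Comput. Geom.} 61 (2019), 325--354.

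\bibitem{B} F. A. Behrend, On sets of integers which contain no three terms in arithmetical progression, {\em Proc. Nat. Acad. Sci. USA} 32 (1946), 331--332.

\bibitem{BGV} Z. Brakerski, C. Gentry and V. Vaikuntanathan, (Leveled) fully homomorphic encryption without bootstrapping, {\em Proc. ITCS} (2012), 309--325.

\bibitem{BK} P. Brass and C. Knauer, On counting point-hyperplane incidences, {\em Comput. Geom.} 25 (2003), 13--20.

\bibitem{CLV} A. Chattopadhyay, S. Lovett and M. Vinyals, Equality alone does not simulate randomness, {\em Proc. 34th Computational Complexity Conference} (2019), Article 14.

\bibitem{CC} D. V. Chudnovsky and G. V. Chudnovsky, Algebraic complexities and algebraic curves over finite fields, {\em J. Complexity} 4 (1988), 285--316.

\bibitem{E} G. Elekes, Sums versus products in number theory, algebra and Erd\H{o}s geometry, in {\em Paul Erd\H{o}s and his Mathematics II}, Bolyai Soc. Math. Stud. 11 (2002), 241--290.

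\bibitem{J06} S. Jukna, On graph complexity, {\em Combin. Probab. Comput.} 15 (2006), 855--876.

\bibitem{Jbook} S. Jukna, {\em Boolean Function Complexity: Advances and Frontiers}, Springer, 2012.

\bibitem{Jsurvey} S. Jukna, Computational complexity of graphs, in {\em Advances in Network Complexity}, Wiley, 2013, 99--153.

\bibitem{Katz} N. H. Katz, On the CNF-complexity of bipartite graphs containing no squares, {\em Lith. Math. J.} 52 (2012), 385--389.

\bibitem{KRS} J. Koll\'ar, L. R\'onyai and T. Szab\'o, Norm-graphs and bipartite Tur\'an numbers, {\em Combinatorica} 16 (1996), 399--406.

\bibitem{KST} T. K\H{o}v\'ari, V. T. S\'os and P. Tur\'an, On a problem of K. Zarankiewicz, {\em Colloq. Math.} 3 (1954), 50--57.

\bibitem{M} J. Matou\v{s}ek, Efficient partition trees, {\em Discrete Comput. Geom.} 8 (1992), 315--334.

\bibitem{N} M. Nair, On Chebyshev-type inequalities for primes, {\em Amer. Math. Monthly} 89 (1982), 126--129.

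\bibitem{O} A. P. Ogg, Hyperelliptic modular curves, {\em Bull. Soc. Math. France} 102 (1974), 449--462.

\bibitem{PRS} P. Pudl\'ak, V. R\"odl and P. Savick\'y, Graph complexity, {\em Acta Inform.} 25 (1988), 515--535.

\bibitem{Ru} A. Rubinstein, Hardness of approximate nearest neighbor search, {\em Proc. 50th STOC} (2018), 1260--1268.

\bibitem{St} H. Stichtenoth, {\em Algebraic Function Fields and Codes}, second edition, Springer, 2009.

\bibitem{ST} B. Sudakov and I. Tomon, Evasive sets, covering by subspaces, and point-hyperplane incidences, {\em Discrete Comput. Geom.} 72 (2024), 1333--1347.

\bibitem{TVZ} M. A. Tsfasman, S. G. Vl\u{a}du\c{t} and Th. Zink, Modular curves, Shimura curves, and Goppa codes, better than Varshamov--Gilbert bound, {\em Math. Nachr.} 109 (1982), 21--28.

\bibitem{V} L. G. Valiant, Graph-theoretic arguments in low-level complexity, {\em Proc. MFCS}, Lecture Notes in Comput. Sci. 53 (1977), 162--176.

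\end{thebibliography}

\end{document}
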